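\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\bbC{{\mathbb C}}
\def\bbF{{\mathbb F}}
\def\bbQ{{\mathbb Q}}
\def\bbZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\Kb{\overline{K}}
\def\one{\mathbf{1}}

\title[Linear Relations in Solvable Extensions]{LINEAR RELATIONS AMONG GALOIS CONJUGATES IN SOLVABLE EXTENSIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Abstract}
We prove that if a linear relation $\sum_{i=1}^n a_i\gamma_i=0$ holds among some Galois conjugates over a global field $K$, then it holds among conjugates in a solvable extension of $K$ of derived length at most $3$. In particular, every relation permitted by Smyth's 1986 conjecture is satisfied by conjugate algebraic numbers that can be expressed by radicals. This answers, for the class of solvable groups, questions of Hardt--Yin and Ellenberg--Hardt about the Galois groups that support a given relation. The construction uses only the local conditions on the $a_i$. It therefore also gives a new proof of Smyth's Conjecture, valid over every number field in the form proposed by Hardt and Yin.

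\section{Introduction}

A linear relation among the roots of an irreducible polynomial involves two pieces of data, the coefficients and the Galois group. Dixon \cite{Dix97} and Girstmair \cite{Gir99} studied the relations compatible with a given group. Smyth \cite{Smy86} left the group free and asked which coefficients occur. He found that if coprime integers $a_1,\dots,a_n$ are the coefficients of such a relation, then no $|a_i|$ exceeds the sum of the others and no prime divides $n-1$ of them. He conjectured that there are no further restrictions.

Hardt and Yin \cite{HY} proved the analogous statement over $\bbF_q(t)$. Guided by work of Speyer \cite{Spe} on triples $(1,1,a)$, they also introduced the following \textit{strong absolute value criteria over $K$}.
\begin{itemize}
\item[(A)] At every archimedean place of $K$, $|a_i|<\sum_{j\neq i}|a_j|$ for all $i$.
\item[(B)] At every nonarchimedean place of $K$, $|a_i|\leq\max_{j\neq i}|a_j|$ for all $i$.
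\end{itemize}
They conjectured \cite[Conj. 10.1]{HY} that a tuple occurs over a number field exactly when it satisfies these criteria or is the tuple of coefficients of a relation among roots of unity. Ellenberg and Hardt \cite{EH} then proved Smyth's Conjecture over $\bbQ$ and over all global function fields, leaving other number fields open.

These constructions all pass through large symmetric groups. For instance, Smyth's solution of $17\gamma_1+19\gamma_2+29\gamma_3=0$ lies in an $S_{425}$-extension (see \cite[\S1]{EH}). Hardt and Yin asked which groups are possible for a given tuple \cite[Question 8.2]{HY}. Their random model, which concerns solutions of a special shape, predicts success for a permutation group of degree $m$ only when its order exceeds $m^{m/(n-1)}$. A solvable permutation group has order at most $24^{(m-1)/3}$ \cite{Dix67}, so one might expect solvable groups to miss most tuples. Ellenberg and Hardt likewise asked what happens when the group is confined to a class of interest, and noted that their methods do not seem to address this \cite[\S1]{EH}.

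Our main result, Theorem \ref{main}, is that solvable groups miss nothing. \textit{Over any global field, every linear relation that occurs among Galois conjugates occurs in a solvable extension of derived length at most $3$.} Abelian extensions do not suffice. We do not use the existence theorems of \cite{HY} or \cite{EH}, and the number field conjecture is obtained along the way.

The idea is as follows. Put $b_i=-a_i/a_n$. We look for a vector which returns to itself under a sequence of operators $\sum_{i<n}b_ih_i$, with the $h_i$ in a metabelian group of monomial matrices. Making time cyclic adds the third layer of the group. The local conditions provide orbits of length about $T$ which almost close up at every place of a suitable finite set. We close them exactly with elementary matrices, which turn out to be products of the same operators up to a scalar. There are two difficulties. The scalar introduces unwanted primes, so we use different scalars on different blocks of coordinates. The correction must also be short compared with $T$, so we spread it over many coordinates and perform it in parallel.

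Section \ref{prelims} fixes terminology, and Section \ref{setup} states the main theorem. Section \ref{elementary} develops the correction, Section \ref{approx} constructs the approximate orbits, and Section \ref{proof-section} combines them. Section \ref{applications} gives consequences for eigenvalues in group rings and for multiplicative relations. Section \ref{smaller} discusses how far the group could be reduced.

\section{Preliminaries}\label{prelims}

Throughout, $K$ is a global field with algebraic closure $\Kb$, and $a_1,\dots,a_n\in K$ are nonzero, with $n\geq2$. \textit{Galois conjugates} are nonzero roots of one irreducible polynomial over $K$. Following \cite{HY}, we call $(a_1,\dots,a_n)$ a \textit{Smyth tuple} if $\sum a_i\gamma_i=0$ for some Galois conjugates $\gamma_1,\dots,\gamma_n$.

In characteristic $p$, a \textit{constant} is an element algebraic over $\bbF_p$. The nonzero constants are the roots of unity.

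Let $L$ be a finite extension of $K$. We fix an absolute value $|\cdot|_v$ at each place $v$ of $L$, induced by an embedding in $\bbC$ when $v$ is archimedean. For a vector $x$ we put $\|x\|_v=\max_i|x_i|_v$. A sequence $(x_T)_{T\geq1}$ in $L$ has \textit{exponential type} if there are a number $C$ and a finite set of places such that, for all $T$, we have $|x_T|_v\leq\exp(CT)$ on that set and $|x_T|_v\leq1$ off it.

For finite groups $H$ and $A$, we write $H\wr A=H^A\rtimes A$ for the regular wreath product. If $A_1,A_2,A_3$ are abelian, then $(A_1\wr A_2)\wr A_3$ has derived length at most $3$.

We need one fact from inverse Galois theory. Over a Hilbertian field, every finite split embedding problem with abelian kernel has a proper solution \cite[Prop. 16.4.5]{FJ}. Consequently, every finite group built from the trivial group by successive split extensions with abelian kernel is a Galois group over $K$. This applies to $((A_1\wr A_2)\wr A_3)\times A_4$ for all finite abelian groups $A_i$.

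\section{Smyth's Conjecture in Solvable Extensions}\label{setup}

We will construct relations in a representation and then transfer them to a field.

\begin{prop}\label{transfer}
Let $G$ be a finite group which is abelian or of the form $(A_1\wr A_2)\wr A_3$ with the $A_i$ abelian. Let $w$ be a nonzero vector in a finite-dimensional $\Kb[G]$-module $V$, and suppose that $\sum a_ig_iw=0$ with $g_i\in G$. Then, for some finite cyclic group $C$, there is a Galois extension of $K$ with group $G\times C$ containing Galois conjugates $\gamma_i$ with $\sum a_i\gamma_i=0$. They can be chosen so that every $K$-linear relation among the $\gamma_i$ also holds among the $g_iw$.
\end{prop}

\begin{proof}
Let $y_1,\dots,y_d$ be a basis of $Y=\{y\in K[G]:(\sum a_ig_i)y=0\}$. For each linear functional $\phi$ on $V$, the map $x\mapsto\sum_g\phi(g^{-1}x)g$ from $V$ to $\Kb[G]$ is $G$-equivariant. These maps send $w$ into $Y\otimes\Kb$, and their common kernel is zero. Hence $d\geq1$, and any element of $K[G]$ which kills every $y_k$ also kills $w$.

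Let $C$ be cyclic of order $d$ and let $E/K$ have Galois group $G\times C$. By the normal basis theorem, $E\cong K[G]^d$ as a $K[G]$-module. Let $\gamma\in E$ correspond to $(y_1,\dots,y_d)$, and take $\gamma_i=g_i\gamma$.
\end{proof}

We can now state the main theorem.

\begin{theorem}\label{main}
Let $K$ be a global field. The following are equivalent for $(a_1,\dots,a_n)\in(K^*)^n$.
\begin{enumerate}
\item $(a_1,\dots,a_n)$ is a Smyth tuple.
\item There are a finite group $G$ and $g_1,\dots,g_n\in G$ such that $\sum a_ig_i$ is not a unit of $K[G]$.
\item The tuple satisfies the strong absolute value criteria over $K$, or $\sum a_i\omega_i=0$ for some roots of unity $\omega_i\in\Kb$.
\item There is a finite Galois extension of $K$, with solvable Galois group of derived length at most $3$, which contains Galois conjugates $\gamma_1,\dots,\gamma_n$ with $\sum a_i\gamma_i=0$.
\end{enumerate}
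If the strong absolute value criteria hold, the $\gamma_i$ in (4) can be chosen so that this is their only $K$-linear relation, up to scaling.
\end{theorem}

Over $\bbQ$, condition (3) is equivalent to Smyth's conditions, because equality in the archimedean inequality gives a relation with $\omega_i=\pm1$.

The substance of the theorem is (3) $\Rightarrow$ (4). The necessity of (3) is due to Smyth \cite[Cor. 2]{Smy86} and to Hardt and Yin \cite[\S10]{HY}. We include the short argument.

\begin{lemma}\label{necessary}
In Theorem \ref{main}, (2) implies (3).
\end{lemma}

\begin{proof}
Fix $i$ and a place of $K$. After multiplying by $g_i^{-1}$ we may assume $g_i=1$. There is a nonzero function $y\colon G\to K$ with
$$a_iy(x)=-\sum_{j\neq i}a_jy(g_j^{-1}x)\qquad\text{for all }x\in G.$$
Taking $x$ with $|y(x)|$ maximal gives (B), or the non-strict form of (A). Suppose equality holds at an archimedean place. Then, at each such $x$, equality in the triangle inequality forces $y(g_j^{-1}x)=\omega_jy(x)$, where $\omega_j=-a_i|a_j|/(a_j|a_i|)$. Thus $|y|$ is also maximal at $g_j^{-1}x$, and iterating gives $\omega_j^{|G|}=1$. Finally, $a_i+\sum_{j\neq i}a_j\omega_j=0$.
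\end{proof}

\section{Programs and Elementary Matrices}\label{elementary}

From here through Proposition \ref{periodic}, we assume the strong absolute value criteria and write
$$r=n-1,\qquad b_i=-a_i/a_n\quad(1\leq i\leq r),\qquad f(X)=\sum_{i=1}^rb_iX^i.$$
In characteristic $p$ we also assume that some $b_i/b_j$ is not a constant. The excluded case is easy and is treated in Section \ref{proof-section}. In either characteristic, these assumptions imply $r\geq2$.

For a finite abelian group $A$, let $(e_x)_{x\in A}$ be the standard basis of $\Kb^A$, with dual basis $(e_x^*)$. Put $\sigma_\delta e_x=e_{x+\delta}$, and put $E_{yx}(u)=1+ue_ye_x^*$ for $y\neq x$.

\begin{definition}
A \emph{phase} is a diagonal matrix whose diagonal entries are roots of unity. A \emph{step on $A$ in direction $\delta$} is an operator $\sum_{i=1}^rb_iD_i\sigma_\delta^i$, where the $D_i$ are phases. A \emph{program of length $\ell$} is a product of $\ell$ steps.
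\end{definition}

Multiplying a step on either side by a phase gives a step. Also, if $\delta$ lies in a subgroup $B\subset A$, then steps in direction $\delta$, chosen independently on the cosets of $B$, together form one step on $A$.

Let $N\geq2r$ be an integer, to be chosen in Proposition \ref{local}. Define
$$s(X)=\prod_\omega f(\omega X)\in K[X],$$
where $\omega$ runs over the $N$ roots of $X^N-1$, counted with multiplicity. Factoring $f$ into linear factors shows that $s$ is a polynomial in $X^N$. Let $\theta$ be a root of unity with $s(\theta)\neq0$. If $\delta$ has order $N$, then
\begin{equation}\label{scalar}
\prod_\omega f(\omega\theta\sigma_\delta)=s(\theta)\cdot1.
\end{equation}
Hence the step $F_\delta=f(\theta\sigma_\delta)$ is invertible, and $s(\theta)F_\delta^{-1}$ is a program of length $N-1$.

\begin{definition}
A \emph{$\theta$-move} on $B=(\bbZ/N)^d$ is an operator $DF_\delta D'F_\delta^{-1}D''$, where $\delta\in B$ has order $N$ and $D,D',D''$ are phases.
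\end{definition}

The identity is a $\theta$-move, and so is the inverse of any $\theta$-move. We will use two further properties.
\begin{itemize}
\item[(M1)] A $\theta$-move multiplied by $s(\theta)$ is a program of length $N$, all of whose steps have direction $\delta$.
\item[(M2)] Let $U$ be a product of $\ell$ $\theta$-moves on a subgroup $B_1\cong(\bbZ/N)^2$ of $B$. An operator which acts as a translate of $U$ on some cosets of $B_1$, and as the identity on the others, is a product of $\ell$ $\theta$-moves on $B$.
\end{itemize}
The first follows from \eqref{scalar}. The second holds because phases can be chosen coset by coset, and trivial phases give the identity.

\begin{lemma}\label{transvection}
There is $\tau=\tau_\theta\in\Kb$ such that, for all $d\geq2$ and all distinct $x,y\in(\bbZ/N)^d$, the matrix $E_{yx}(\tau)$ is a product of a bounded number of $\theta$-moves. In characteristic $0$ we may take $\tau$ to be an integer at least $2$. In characteristic $p$ we may take it to be transcendental over $\bbF_p$.
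\end{lemma}

\begin{proof}
Any two points lie in one coset of a subgroup isomorphic to $(\bbZ/N)^2$. By (M2), it suffices to treat $B=(\bbZ/N)^2$. Let $\Gamma$ be the group generated by the $\theta$-moves. It is normalized by the translations and the automorphisms of $B$. So for $\beta\neq0$ the additive group
$$U_\beta=\{u\in\Kb:E_{x+\beta,x}(u)\in\Gamma\}$$
is independent of $x$, and it is the same for all $\beta$ of order $N$. The commutator relation for elementary matrices gives
\begin{equation}\label{commutator}
U_\beta U_{\beta'}\subset U_{\beta+\beta'}\qquad\text{when }\beta,\ \beta',\ \beta+\beta'\neq0.
\end{equation}

Fix $\delta$ of order $N$ and identify $\langle\delta\rangle$ with $\bbZ/N$. Write $F=F_\delta$ and $F^{-1}=\sum_xc_x\sigma_\delta^{-x}$. We claim that $c_x\neq0$ for some $x\notin\{1,\dots,r\}$. Otherwise $f(\theta X)\sum_{x=1}^rc_xX^{-x}\equiv1\pmod{X^N-1}$. The exponents on the left lie between $1-r$ and $r-1$, so this is an identity of Laurent polynomials. That is impossible, since $f$ is not a monomial. For this $x$ we have
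$$e_x^*Fe_0=0,\qquad e_0^*F^{-1}e_x=c_x\neq0.$$

Let $\zeta\neq1$ be a root of unity, and put $R_y=1+(\zeta-1)e_ye_y^*$ and $R'=FR_0F^{-1}$. These are $\theta$-moves. We have $e_x^*R'=e_x^*$ and $R'e_x=e_x+(\zeta-1)c_xFe_0$, whence
$$W:=R_x^{-1}R'R_xR'^{-1}=1+(\zeta-1)^2c_x(Fe_0)e_x^*.$$
For $1\leq i\leq r$ it follows that
$$R_iWR_i^{-1}W^{-1}=E_{ix}(u_i),\qquad u_i=(\zeta-1)^3c_x\theta^ib_i\neq0.$$
Thus $u_i\in U_{\beta_i}$, where $\beta_i=(i-x)\delta$.

By \eqref{commutator}, the set $\{0\}\cup\{\beta:U_\beta\neq0\}$ is a subgroup of $B$. It contains $\beta_2-\beta_1=\delta$, so we can choose a nonzero $u\in U_\delta$. Every $(k,l)\in B$ is the sum of the elements $(1,l-1)$ and $(k-1,1)$ of order $N$. Hence $u^2$ lies in $U=\bigcap_{\beta\neq0}U_\beta$, which is closed under subtraction and, by \eqref{commutator}, under multiplication.

In characteristic $0$, the number $u^2$ is a root of an integer polynomial with nonzero constant term. That constant term lies in $U$, and a suitable multiple of it serves as $\tau$. In characteristic $p$, given $\beta\neq0$, choose $\beta'\notin\{0,\beta_i,\beta\}$. Then $u_iu^2\in U_{\beta'}$ and $u_iu^4\in U_\beta$. So every $u_iu^4$ lies in $U$. These elements are not all constants, since the $b_i/b_j$ are not.
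\end{proof}

Let $Z_\theta$ be $\bbZ$ in characteristic $0$ and $\bbF_p[\tau]$ in characteristic $p$. We give it the usual absolute value, which in the second case is $|u|=p^{\deg u}$.

The next lemma applies a whole matrix in about the time needed for one entry. It is essential that the coefficient of $\log R$ does not depend on the size of the matrix. The proof combines two known devices: words of logarithmic length for elementary matrices \cite{LMR,Ril}, and Bennett's method of computing, copying and uncomputing \cite{Ben}.

\begin{lemma}\label{parallel}
There is a number $C_\theta$, depending only on $f$, $N$ and $\theta$, with the following property. Let $X,Y$ be disjoint subsets of $(\bbZ/N)^d$ of size at most $k$, where $N^{d-2}\geq k^2+2k$. Let $R\geq1$, and let $u_{yx}\in\tau^3Z_\theta$ satisfy $|u_{yx}|\leq R$ for $y\in Y$ and $x\in X$. Then some product of at most $C_\theta(k^2+\log R)$ $\theta$-moves agrees with $1+\sum u_{yx}e_ye_x^*$ on all vectors supported on $X\cup Y$.
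\end{lemma}

\begin{proof}
Define $q_0=1$, $q_1=\tau$ and $q_{m+1}=\tau q_m+q_{m-1}$. For some $h=O(1+\log R)$, each $u_{yx}/\tau^3$ has an expansion $\sum_{m<h}c_mq_m$ with bounded integer digits $c_m$. In characteristic $0$ the greedy algorithm gives $|c_m|\leq\tau$, because $\tau q_m\leq q_{m+1}\leq(\tau+1)q_m$. In characteristic $p$ we can take $0\leq c_m<p$, because $q_m$ is monic of degree $m$.

Fix a subgroup $B_1\cong(\bbZ/N)^2$ and three points in it. Give each pair $(y,x)$ its own coset of $B_1$, disjoint from $X\cup Y$. In that coset, let $P_0,P_1,P_2$ denote the coordinates at a translate of the three points. They are initially zero. Let $w_x$ and $w_y$ denote the coordinates at $x$ and $y$. Proceed as follows.
\begin{enumerate}
\item For each pair in turn, add $\tau w_x$ to $P_0$.
\item For $m=h-1,\dots,0$, and for all pairs simultaneously, add $\tau P_1+\tau c_mP_0$ to $P_2$, and then exchange the names $P_1$ and $P_2$. At the end, $P_1=\tau P_0\sum c_mq_m=u_{yx}w_x/\tau$.
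\item For each pair in turn, add $\tau P_1$ to $w_y$.
\item Undo (2), and then undo (1).
\end{enumerate}
This has the required effect. By Lemma \ref{transvection}, (1) and (3) take $O(k^2)$ moves. Each round of (2) consists of boundedly many operations, each of which applies translates of one matrix $E(\pm\tau)$ on a chosen set of cosets. By (M2), a round takes $O(1)$ moves, regardless of the number of pairs.
\end{proof}

\subsection{Relations with Small Coefficients}
The corrections we need are too large for Lemma \ref{parallel} as they stand. We make their coefficients small by storing each number $\alpha$ as a vector $\alpha\lambda$. Rounding to lattice points to obtain a matrix with a prescribed eigenvector is also the first step of Speyer's argument \cite{Spe}.

\begin{lemma}\label{ruler}
Let $L/K$ be a finite extension containing $\tau$. Let $\alpha_1,\dots,\alpha_h,\gamma$ be sequences of exponential type in $L$, indexed by $T$, and let $\epsilon>0$. There is an integer $k$, independent of $T$, with the following property. If $T$ is sufficiently large and $|\gamma|_v\leq\max_i|\alpha_i|_v$ at every place $v$ of $L$, then
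$$\gamma\lambda=\sum_{i=1}^h\alpha_iM_i\lambda$$
for some nonzero $\lambda\in L^k$ and some $k\times k$ matrices $M_i$ over $Z_\theta$ whose entries have absolute value at most $\exp(\epsilon T)$.
\end{lemma}

\begin{proof}
We may assume that some $\alpha_i$ is nonzero. Write $Z=Z_\theta$, and let $Q_\infty$ be the completion of its fraction field. The integral closure $\cO$ of $Z$ in $L$ has a $Z$-basis $\omega_1,\dots,\omega_g$. On $L_\infty=L\otimes_ZQ_\infty=\prod_{v\mid\infty}L_v$, let $\|\cdot\|$ be the maximum of the absolute values extending that of $Z$. This norm is equivalent to the maximum of the coordinates in the basis $(\omega_l)$. After multiplying our sequences by $c^T$ for a suitable nonzero $c\in Z$, we may assume that they lie in $\cO$ and have norm at most $\exp(CT)$, with $C>0$.

Let $R$ be the largest power of $\tau$ with $|R|\leq\exp(\epsilon T)$, and fix an integer $\ell>C/\epsilon$. Let $\lambda$ have entries $\omega_lR^m$ for $1\leq l\leq g$ and $0\leq m<\ell$. For each entry $z$ of $\lambda$, consider the equation
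\begin{equation}\label{bezout}
\sum_i\alpha_iy_i=\gamma z.
\end{equation}
The hypothesis at the places of $\cO$ says that $\gamma\in\sum\alpha_i\cO$, so there is a solution $y\in\cO^h$. At each $v\mid\infty$, dividing $\gamma z$ by the largest $\alpha_i$ gives a solution over $L_v$. Together these form a solution $y^\infty\in L_\infty^h$ with $\|y^\infty\|\leq\|z\|=O(|R|^{\ell-1})$.

The solutions in $L_\infty^h$ of the homogeneous equation are spanned over $Q_\infty$ by the vectors $\omega_l(\alpha_ie_j-\alpha_je_i)\in\cO^h$. Express $y-y^\infty$ in terms of these, round the coefficients to $Z$, and subtract the resulting vector from $y$. We obtain a solution of \eqref{bezout} in $\cO^h$ of norm
$$O\big(|R|^{\ell-1}+\exp(CT)\big)=o(|R|^\ell).$$
For large $T$, expanding its coordinates in base $R$ writes each $y_i$ as a $Z$-linear combination of the entries of $\lambda$, with coefficients of absolute value at most $|R|$. These coefficients form the row of $M_i$ indexed by $z$.
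\end{proof}

\section{Approximate Periodic Orbits}\label{approx}

We now turn the absolute value criteria into programs. In this section $\sigma=\sigma_1$ acts on $\Kb^{\bbZ/N}$, and $\one$ is the vector with all entries $1$. Since tuples of roots of unity are Zariski dense, we can fix $r$ linearly independent tuples $(\zeta_1,\dots,\zeta_r)$ of roots of unity, each with $\sum b_i\zeta_i\neq0$. We call them the \textit{test tuples}. Their purpose is to give the last assertion of Theorem \ref{main}.

\begin{prop}\label{local}
There are integers $N\geq2r$ and $\ell\geq1$, a finite extension $L/K$, and a finite family $(\theta_j,\Psi_j)_{j\in J}$ as follows. Each $\theta_j\in L$ is a root of unity with $s(\theta_j)\neq0$. Each $\Psi_j$ is a program of length $\ell$ on $\bbZ/N$, defined over $L$, with all steps in direction $1$. The operators $\Phi_j=s(\theta_j)\Psi_j$ have these properties.
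\begin{enumerate}
\item Each $\Phi_j$ has an eigenvector $\eta_j\in L^N$ with eigenvalue $m_j\neq0$.
\item At each place $v$ of $L$, one of the following holds.
\begin{itemize}
\item[(a)] The place $v$ is nonarchimedean, and $|m_o|_v=1$ for some $o\in J$.
\item[(b)] For some $o,o'\in J$, the operators $\Phi_o$ and $\Phi_{o'}$ have a common eigenvector $\xi\in L^N$, with respective eigenvalues $P$ and $Q$ satisfying $|P|_v>1>|PQ|_v$.
\end{itemize}
\item For each test tuple there is $j$ with $\Psi_j=(\sum b_i\zeta_i\sigma^i)^\ell$ and $\eta_j=\one$.
\end{enumerate}
\end{prop}

\begin{proof}
For a nonarchimedean place $v$ of $K$, put $H_v=\max_i|b_i|_v$. Criterion (B) says that $H_v\geq1$, and that the maximum is attained at least twice if $H_v>1$. Let $S_0$ be the finite set consisting of the archimedean places and the places with $H_v>1$. Extend each $v\in S_0$ to $\Kb$.

If $v\in S_0$ is nonarchimedean, the Newton polygon shows that $f$ has a root $\rho_v$ with $|\rho_v|_v=1$. The unit group of a nonarchimedean local field is profinite. So we can choose $N\geq2r$ such that, for all these $v$,
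\begin{equation}\label{choiceN}
|\rho_v^N-1|_v<H_v^{-2r}.
\end{equation}

Next we choose two roots of unity. The Gauss norm of $s$ at a nonarchimedean place $v$ is $H_v^N$. If $\theta$ has sufficiently large prime order, its reductions at the places above $v$ have that same order, and so avoid the finitely many roots of the normalized reduction of $s$. Then $|s(\theta)|=H_v^N$ at every place above $v$. Choose $\theta'$ with $s(\theta')\neq0$ for which this holds at all nonarchimedean $v\in S_0$. It fails for $\theta'$ at only finitely many other $v$. Choose $\theta''$ with $s(\theta'')\neq0$ for which it holds at those. At every place not above $S_0$, one of $s(\theta')$ and $s(\theta'')$ is now a unit.

Call a product of $N$ steps on $\bbZ/N$ in direction $1$ a \textit{block}. By \eqref{scalar}, the scalars $s(\theta')$ and $s(\theta'')$ are blocks. We claim that for each $v\in S_0$ there are two blocks, neither of them nilpotent, with a common eigenvector whose eigenvalues satisfy
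\begin{equation}\label{hyperbolic}
|P_0|_v>1>|P_0Q_0|_v.
\end{equation}

\textit{Suppose $v$ is archimedean.} On the torus $|z_1|=\dots=|z_r|=1$, the function $|\sum b_iz_i|$ has maximum $\sum|b_i|$ and minimum $\max(0,\,2\max|b_i|-\sum|b_i|)$. By (A), these lie strictly on either side of $1$. By connectedness and the density of torsion points, there are roots of unity $\zeta_i^\pm$ such that $\mu_\pm=\sum b_i\zeta_i^\pm$ satisfy $|\mu_+|>1>|\mu_+\mu_-|>0$. Take the blocks $(\sum b_i\zeta_i^\pm\sigma^i)^N$ and the eigenvector $\one$.

\textit{Suppose $v$ is nonarchimedean.} Let $i$ be the least index with $|b_i|_v=H_v$, and put $F_0=b_i^{-1}\sigma^{-i}f(\sigma)$. This matrix is integral at $v$. Modulo $\rho_v^N-1$, it has the left null vector $(1,\rho_v,\dots,\rho_v^{N-1})$. So \eqref{choiceN} gives $|\det F_0|_v<H_v^{-2r}$.

The reduction of $F_0$ has the form $1+c_1\sigma+\dots+c_{r-1}\sigma^{r-1}$. Its principal submatrix on $\{0,\dots,N-r\}$ is triangular with ones on the diagonal. For diagonal $D$, the coefficient of $X^{r-1}$ in $\det(X-DF_0)$ therefore reduces to a nonzero polynomial in the entries of $D$. The residue field of $\Kb$ is infinite, and its nonzero elements lift to roots of unity. Hence we can choose a phase $D$ for which this coefficient is a unit.

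Then at most $r-1$ of the $N$ eigenvalues of $DF_0$ are nonunits. In particular $DF_0$ is not nilpotent, and the bound on the determinant gives an eigenvalue $\nu$, possibly zero, with $|\nu|_v<H_v^{-2}$. The operator
$$(b_iDF_0)^N=\prod_{m=0}^{N-1}\big(\sigma^{-mi}D\sigma^{mi}f(\sigma)\big)$$
is a block, and its eigenvalue $Q_0=(b_i\nu)^N$ satisfies $|Q_0|_v<H_v^{-N}$. For the other block take the scalar $P_0=s(\theta')$, which has absolute value $H_v^N$. This proves the claim.

A conjugate of a block over $K$ is a block, and all extensions of $v$ to $\Kb$ are conjugate. So the finitely many conjugates of these blocks provide \eqref{hyperbolic} at every place above $S_0$. Add to this list the block $s(\theta')$ and the blocks $(\sum b_i\zeta_i\sigma^i)^N$ for the test tuples. Pair every block in the list with $\theta'$, and then add the block $s(\theta'')$ paired with $\theta''$. Let $J$ index these pairs. Let $L$ contain all the roots of unity, eigenvalues and eigenvector entries involved.

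Finally, let $\Psi_j$ be the $k$-th power of the $j$-th block, so that $\ell=kN$. Properties (1) and (3) are clear. The two scalar blocks give (2a) at places not above $S_0$. At the finitely many places of $L$ above $S_0$ we have $P=s(\theta')P_0^k$ and $Q=s(\theta')Q_0^k$, so (2b) holds when $k$ is large.
\end{proof}

Fix these data, and enlarge $L$ to contain all $\tau_j:=\tau_{\theta_j}$. By repeating members of the family, we also arrange that $|J|$ is a power of $N$.

\begin{definition}
A \emph{loop} consists of indices $j_t\in J$ and vectors $x_t\in L^N$ for $t\in\bbZ/3$. The indices are fixed, and the entries of the vectors are sequences of exponential type in $T$. Given a finite family of loops, $t\in\bbZ/3$ and $j\in J$, put
$$\alpha_{t,j}=(\Phi_j^Tx_t),\qquad\beta_{t,j}=(x_{t+1}),$$
where in both cases we concatenate over the loops with $j_t=j$.
\end{definition}

Here $\Phi_j^T$ is the $T$-th power of $\Phi_j$. We think of $\alpha_{t,j}$ as what the $j$-th operator produces in round $t$, and of $\beta_{t,j}$ as what the next round requires.

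\begin{prop}\label{loops}
There is a finite family of loops such that, for infinitely many $T$,
\begin{equation}\label{close}
\|\beta_{t,j}-\alpha_{t,j}\|_v\leq|\tau_j|_v^6\,\min\big(\|\alpha_{t,j}\|_v,\|\beta_{t,j}\|_v\big)
\end{equation}
for all $t$, all $j$ and all places $v$ of $L$. For each $j$, the family contains a loop in which $j_0=j$ and $x_0$ is a nonzero multiple of $\eta_j$.
\end{prop}

\begin{proof}
Case (a) of Proposition \ref{local} holds at all but finitely many places. Fix data as in case (b) at each of the remaining ones. Choose a finite set $S$ of at least two places of $L$, containing these remaining places, such that the following holds outside $S$. The entries of all the $\Phi_j$ and $\xi$, and all the $P$ and $Q$, are integral. The $\tau_j$, the $m_j$ and the nonzero entries of the $\eta_j$ are units. By the $S$-unit theorem, for each $v\in S$ there is an $S$-unit $\kappa_v$ with $|\kappa_v|_v>1$ and $|\kappa_v|_w<1$ for $w\in S\setminus\{v\}$. We let $T$ tend to infinity through the factorials.

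For $v\in S$ we define a family $\Lambda_v$, using the index $o$ attached to $v$. It consists of the three cyclic rotations of each of the following loops.
$$\begin{array}{l|c|c}
&(j_0,j_1,j_2)&(x_0,x_1,x_2)\\ \hline
\text{in case (a)}&(o,o,o)&(\eta_o,\ \eta_o,\ \eta_o)\\
\text{in case (b)}&(o,o,o')&((PQ)^T\xi,\ \xi,\ P^T\xi)\\
\text{in both cases, for each }j\in J&(j,o,o)&\kappa_v^{-cT}(\eta_j,\ m_j^T\eta_j,\ 0)
\end{array}$$
Here $c$ is a positive integer so large that, in the last row, all the vectors $x_t$ and $\Phi_{j_t}^Tx_t$ tend to zero at $v$.

Form $\alpha_{t,j}$ and $\beta_{t,j}$ for $\Lambda_v$ alone. The discrepancy $\Phi_{j_t}^Tx_t-x_{t+1}$ vanishes whenever $j_t\neq o$, so $\alpha_{t,j}=\beta_{t,j}$ for $j\neq o$. In case (a), we have $\|\alpha_{t,o}\|_v\geq\|\eta_o\|_v$, and the first row has discrepancy $(m_o^T-1)\eta_o$. This tends to zero at $v$, since $m_o$ is a unit and $T$ runs through the factorials. In case (b), we have $\|\alpha_{t,o}\|_v\geq|P|_v^T\|\xi\|_v$, and the only discrepancy in the second row is $((P^2Q)^T-1)\xi$. This is $o(|P|_v^T)$ because $|PQ|_v<1<|P|_v$. In both cases, for all $t$ and $j$,
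\begin{equation}\label{ratio}
\|\beta_{t,j}-\alpha_{t,j}\|_v=o(\|\alpha_{t,j}\|_v).
\end{equation}
The last row also shows that $\|\alpha_{t,j}\|_v\geq\exp(-CT)$ for some $C$. Increasing $C$, we may assume that, for all the families $\Lambda_v$, every entry of $\alpha_{t,j}$ and $\beta_{t,j}$ is at most $\exp(CT)$ at every place of $S$.

Now multiply all vectors of $\Lambda_v$ by $\kappa_v^{c'T}$, and take the union over $v\in S$. Choose the positive integer $c'$ so that $|\kappa_v|_v^{c'}>\exp(2C)$ for all $v\in S$. At a place $v\in S$, the entries coming from $\Lambda_w$ with $w\neq v$ are still at most $\exp(CT)$. They are negligible compared with the norm of the part coming from $\Lambda_v$. Hence \eqref{ratio} holds for the union at every $v\in S$, which gives \eqref{close} there for large $T$.

At $v\notin S$, all entries of $\alpha_{t,j}$ and $\beta_{t,j}$ are integral. The last row of the table supplies a unit entry to each of these vectors. So the right side of \eqref{close} equals $1$, and the left side is at most $1$. The last row also gives the final assertion.
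\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof-section}

We now use the results of Section \ref{elementary} to close the loops.

\begin{prop}\label{periodic}
There are finite abelian groups $A_1,A_2,A_3$, a finite-dimensional representation $V$ of $G=(A_1\wr A_2)\wr A_3$ over $\Kb$, elements $g_1,\dots,g_r\in G$ and a vector $w\in V$ such that $\sum_{i=1}^rb_ig_iw=w$ and $g_1w,\dots,g_rw$ are linearly independent.
\end{prop}

\begin{proof}
Take the loops of Proposition \ref{loops}. Fix $\epsilon>0$ with $3|J|C_{\theta_j}\epsilon<1$ for all $j$. We will choose an integer $k$, then a group $A$, and only then a large $T$ for which \eqref{close} holds.

\textit{Step 1: Small coefficients.} Put $\gamma_{t,j}=(\beta_{t,j}-\alpha_{t,j})/\tau_j^3$. By \eqref{close}, each entry of $\gamma_{t,j}/\tau_j^3$ is bounded at every place both by $\|\alpha_{t,j}\|_v$ and by $\|\beta_{t,j}\|_v$. Apply Lemma \ref{ruler} twice to each such entry, and let $\lambda$ be the tensor product of all the resulting vectors. Its length $k$ is independent of $T$. Each identity from the lemma remains true for $\lambda$ after its matrices are tensored with identity matrices. Thus, for each $t$ and $j$,
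\begin{equation}\label{small}
\gamma_{t,j}\otimes\lambda=M(\alpha_{t,j}\otimes\lambda)=M'(\beta_{t,j}\otimes\lambda),
\end{equation}
where $M$ and $M'$ have entries in $\tau_j^3Z_{\theta_j}$ of absolute value at most $|\tau_j|^3\exp(\epsilon T)$.

\textit{Step 2: Layout.} Identify the set $J$ with a power of the group $\bbZ/N$, and put
$$A=\bbZ/N\times J^3\times(\bbZ/N)^d.$$
Here $d$ is large in terms of $k$ and the number of loops, and it is independent of $T$. Index the three factors $J$ by $t\in\bbZ/3$. Let $A_{t,j}$ be the set of elements whose $t$-th $J$-coordinate is $j$. For fixed $t$, these sets are the cosets of a subgroup isomorphic to a power of $\bbZ/N$.

A \textit{column} is a coset of the first factor $\bbZ/N$. Give each loop $k$ columns with $J^3$-coordinate $(j_0,j_1,j_2)$, using different columns for different loops. The columns of a loop lie in $A_{t,j}$ exactly when $j_t=j$. Let $w_t\in\Kb^A$ be the vector which is $x_t\otimes\lambda$ on the columns of each loop and is zero elsewhere.

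\textit{Step 3: The correction.} Fix $t$ and $j$, and omit them from the notation for $\alpha,\beta,\gamma$. Let $X$ be the union of the assigned columns in $A_{t,j}$. Let $Y\subset A_{t,j}$ be a disjoint set of the same size. On vectors supported on $X\cup Y$, three applications of Lemma \ref{parallel}, with the matrices $M$, $\tau_j^3\cdot1$ and $-M'$, give
$$(\alpha\otimes\lambda,\,0)\mapsto(\alpha\otimes\lambda,\,\gamma\otimes\lambda)\mapsto(\beta\otimes\lambda,\,\gamma\otimes\lambda)\mapsto(\beta\otimes\lambda,\,0).$$
Here we used \eqref{small}, and the roles of $X$ and $Y$ are exchanged in the middle application. The composite $U_j$ is a product of at most $3C_{\theta_j}\epsilon T+O(1)$ $\theta_j$-moves on $A_{t,j}$. For large $T$, this number is at most $T/|J|$.

\textit{Step 4: One round.} Keep $t$ fixed. List the moves making up the $U_j$, taking one $j$ after another, and add identity moves until the list has length exactly $T$. To a listed move on $A_{t,j}$, associate the operator on $\Kb^A$ which is $s(\theta_j)$ times that move on $A_{t,j}$ and is the scalar $s(\theta_{j'})$ on each other $A_{t,j'}$. By (M1) and \eqref{scalar}, on each coset this is a product of $N$ steps, all in one common direction. It is therefore a program of length $N$ on $A$. The product of these $T$ programs acts on each $A_{t,j}$ as $s(\theta_j)^TU_j$.

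Precede it by the program of length $\ell T$ which, for every $j$, applies $\Psi_j^T$ to each column in $A_{t,j}$. Since $\Phi_j=s(\theta_j)\Psi_j$, the combined program takes the restriction of $w_t$ to $A_{t,j}$ to
$$U_j(\alpha_{t,j}\otimes\lambda)=\beta_{t,j}\otimes\lambda.$$
In other words, it takes $w_t$ to $w_{t+1}$.

\textit{Step 5: Cyclic time.} The three rounds form a program of length $\Theta=3(\ell+N)T$ which fixes $w_0$. Write its steps as $\sum_ib_ih_{i,u}$ for $u\in\bbZ/\Theta$, each $h_{i,u}$ being a phase times a translation. Let $w^{(u)}$ be the vector reached from $w_0$ after $u$ steps. The finitely many roots of unity which occur generate a cyclic group $\mu$, and the $h_{i,u}$ lie in the monomial group $\mu\wr A$.

The group $G=(\mu\wr A)\wr\bbZ/\Theta$ acts on $V=\bigoplus_{u\in\bbZ/\Theta}\Kb^A$. Define $g_i\in G$ by $(g_iy)^{(u+1)}=h_{i,u}y^{(u)}$. Then $w=(w^{(u)})_u$ satisfies $\sum b_ig_iw=w$.

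Finally, let $(\zeta_i)$ be a test tuple. By Propositions \ref{local}(3) and \ref{loops}, there is a column on which $w_0$ is a nonzero multiple of $\one$ and $h_{i,0}$ acts as $\zeta_i\sigma^i$. At a coordinate of $V$ in this column with $u=1$, the entries of $g_1w,\dots,g_rw$ form a nonzero multiple of $(\zeta_1,\dots,\zeta_r)$. The $r$ test tuples are linearly independent, so the $g_iw$ are too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(4) $\Rightarrow$ (1) is trivial. For (1) $\Rightarrow$ (2), let $G$ be the group of $K$-automorphisms of the normal closure of $K(\gamma_1)$, and write $\gamma_i=g_i\gamma_1$. Then $\sum a_ig_i$ kills $\gamma_1\neq0$. Lemma \ref{necessary} gives (2) $\Rightarrow$ (3).

It remains to prove (3) $\Rightarrow$ (4) and the final assertion. If $\sum a_i\omega_i=0$ for roots of unity $\omega_i$, apply Proposition \ref{transfer} to the group they generate, acting on $\Kb$. So assume the strong absolute value criteria.

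Suppose first that $K$ has characteristic $p$ and all $b_i/b_j$ are constants. By (B), $|b_i|_v\geq1$ for all $v$, so the $b_i$ are constants by the product formula. For $i\leq r$, let $g_i$ be the $r\times r$ diagonal matrix formed from the $i$-th entries of the test tuples. Then $g_n=\sum b_ig_i$ is also a phase, so the $g_i$ generate a finite abelian group. Take $w=(1,\dots,1)$.

In all other cases, take $g_1,\dots,g_r$ and $w$ from Proposition \ref{periodic}, and put $g_n=1$. Either way, $\sum_{i=1}^na_ig_iw=0$ and $g_1w,\dots,g_{n-1}w$ are linearly independent. Proposition \ref{transfer} completes the proof.
\end{proof}

\section{Eigenvalues and Multiplicative Relations}\label{applications}

Ellenberg and Hardt \cite[\S1]{EH} ask for the set of eigenvalues of the elements $\sum b_ig_i$, with fixed coefficients, as $G$ ranges over a class of finite groups. Theorem \ref{main} determines this set for every class containing the solvable groups of derived length at most $3$.

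\begin{cor}\label{eigenvalues}
Let $b_1,\dots,b_r$ be nonzero algebraic numbers, with $r\geq2$. Every eigenvalue of an element $\sum b_ig_i$ in the regular representation of a finite group is also an eigenvalue of such an element for a solvable group of derived length at most $3$. When all $b_i=1$, these eigenvalues are exactly the algebraic integers whose conjugates all have absolute value less than $r$, together with the numbers $r\omega$ for roots of unity $\omega$.
\end{cor}

\begin{proof}
For an eigenvalue $\alpha\neq0$, apply (2) $\Rightarrow$ (4) to $(b_1,\dots,b_r,-\alpha)$ over a number field containing the entries, and normalize $g_{r+1}=1$. For $\alpha=0$, apply it to $(b_1,\dots,b_r)$.

Now let all $b_i=1$. The numbers $0$ and $r\omega$ occur for cyclic groups. For $\alpha\neq0$, the tuple $(1,\dots,1,-\alpha)$ satisfies the strong absolute value criteria exactly when $\alpha$ is an algebraic integer whose conjugates all have absolute value less than $r$. A sum of $r$ roots of unity is either such an integer or of the form $r\omega$.
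\end{proof}

Smyth \cite{Smy86} also considered multiplicative relations. These too can be solved by radicals.

\begin{cor}
Let $(a_1,\dots,a_n)$ be a Smyth tuple of nonzero integers. Then some Galois extension of $\bbQ$, with solvable group of derived length at most $3$, contains Galois conjugates $\gamma_i$ which are not roots of unity and satisfy $\prod\gamma_i^{a_i}=1$.
\end{cor}

\begin{proof}
Theorem \ref{main} gives such an extension $E$, with group $G$, in which some $\sum a_ig_i$ is not a unit of $\bbQ[G]$. Choose a nonzero $y=\sum y_gg\in\bbZ[G]$ with $(\sum a_ig_i)y=0$. Let $\pi$ generate a positive power of a prime ideal of $E$ lying over a completely split prime. The conjugates of $\pi$ are multiplicatively independent. Take $\gamma=\prod_gg(\pi)^{y_g}$ and $\gamma_i=g_i\gamma$.
\end{proof}

\section{Smaller Galois Groups}\label{smaller}

We end with two elementary limits on how far Theorem \ref{main} can be improved.

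\begin{prop}
Suppose that $\sum a_i\gamma_i=0$ for Galois conjugates in a Galois extension of $K$ with group $G$.
\begin{enumerate}
\item If $G$ is abelian, then $\sum a_i\omega_i=0$ for some roots of unity $\omega_i$.
\item If $K=\bbQ$, the $a_i$ are integers and $G$ is a $p$-group, then $p$ divides $\sum a_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Some $\sum a_ig_i$ is not a unit of $K[G]$. In (1), it lies in a maximal ideal of $\Kb[G]$, so a character of $G$ kills it. In (2), its determinant on $\bbZ[G]$ is zero, so it is not a unit of $\bbF_p[G]$. This is a local ring whose maximal ideal is the augmentation ideal.
\end{proof}

The triple $(3,4,5)$ is a Smyth tuple over $\bbQ$. A relation $3\omega+4\omega'+5=0$ with $|\omega|=|\omega'|=1$ forces $\omega=(-3\pm4i)/5$, which is not an algebraic integer. So this triple does not occur in an abelian extension, and the best possible bound on the derived length in Theorem \ref{main} is $2$ or $3$. We do not know which. Our construction changes the direction of its steps over time, and this is the source of the third layer.

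\begin{question}
Does every Smyth tuple over $\bbQ$ occur in a metabelian extension? Does every one occur in a nilpotent extension?
\end{question}

\end{document}
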